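# Entanglement breaks the Lovász–Kneser theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Kneser graph $K(n,k)$ has chromatic number $n-2k+2$. Wocjan, Elphick and Darbari asked whether its quantum chromatic number is always the same. We show that it is not: twelve quantum colours suffice whenever $n-2k$ is at most a small multiple of $\sqrt n$. We also show that the quantum chromatic number of every graph is bounded by a function of its projective rank, and hence of its fractional chromatic number. We also treat a version of the problem in pure matrix algebra, the setting of the Kochen–Specker theorem of Ben-Zvi, Ma and Reyes. The self-adjoint case uses quantum expanders.

## 1. Introduction

Graphs are finite and simple, and $x\sim y$ denotes adjacency. An *idempotent $c$-colouring* of $G$ over a ring $R$ assigns to each vertex $x$ pairwise orthogonal idempotents $Q_x^1,\dots,Q_x^c\in M_d(R)$, for some $d\ge1$, such that
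$$\sum_aQ_x^a=I,\qquad Q_x^aQ_y^a=0\quad\text{whenever }x\sim y.$$
It is a *quantum colouring* if $R=\mathbb C$ and all $Q_x^a$ are self-adjoint. The least number of colours in a quantum colouring is the *quantum chromatic number* $\chi_q(G)$. It is the number of colours that entangled players need to win the colouring game with certainty [2].

The *projective rank* $\xi_f(G)$ is the infimum of $d/r$ over families of rank-$r$ projections $P_x\in M_d(\mathbb C)$ with $P_xP_y=0$ for $x\sim y$. It is at most $\chi_q(G)$ and at most the fractional chromatic number $\chi_f(G)$ [3].

The *entangled chromatic number* $\chi^*(G)$ governs zero-error source coding with entanglement [4]. It is the least $c$ for which there are positive semidefinite matrices $\rho_x^1,\dots,\rho_x^c$ such that $\rho_x^a\rho_y^a=0$ for $x\sim y$, and $\sum_a\rho_x^a$ is nonzero and independent of $x$.

For $n\ge2k$, the vertices of $K(n,k)$ are the $k$-subsets of $[n]$, adjacent when disjoint. Coordinate projections give $\xi_f(K(n,k))\le n/k$.

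### Previous results

Lovász [5] proved that $\chi(K(n,k))=n-2k+2$. Wocjan, Elphick and Darbari proved that $\chi_q(K(n,2))=n-2$ and asked whether $\chi_q=\chi$ for all Kneser graphs [6, §4]. To my knowledge, no upper bound below $n-2k+2$ was known for any Kneser graph.

The known general upper bounds on $\chi_q$ use representations of $G$ by orthogonal vectors [2]. In particular, Lalonde [7] proved $\chi_q\le(1+o(1))\xi_{\mathbb R}$, where $\xi_{\mathbb R}$ is the real orthogonal rank. This does not help for Kneser graphs, because Haviv [8] proved $\xi_{\mathbb R}(K(n,k))=n-2k+2$.

Ciardo and Mottet [9], building on [10], recently constructed graphs with $\chi_q=3$ and arbitrarily large $\chi$. Their graphs are obtained from the magic square by a chain of PCP reductions. That construction does not bound $\chi_q$ for a prescribed graph.

### New results

**Theorem A.** There is an absolute constant $\varepsilon_0>0$ such that, if $n\ge 2k$ and $n-2k+1\le\varepsilon_0\sqrt n$, then
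$$\chi_q(K(n,k))\le12\qquad\text{and}\qquad\chi^*(K(n,k))\le6.$$

This answers the question of [6] negatively, with an unbounded gap. It follows that no lower bound on $\chi$ that is tight for Kneser graphs, such as Lovász's topological bound, holds for $\chi_q$ even approximately.

**Theorem B.** There is an absolute constant $C$ such that every graph $G$ with an edge satisfies, with $t=\xi_f(G)\ge2$,
$$\chi_q(G)\le\exp(Ct\log^2t)\qquad\text{and}\qquad\chi^*(G)\le Ct^8.$$

Thus **a class of graphs has bounded quantum chromatic number if and only if it has bounded projective rank**. In particular, $\chi_q$ is bounded by a function of $\chi_f$, which is false for $\chi$. For example, $\chi_q(K(3k,k))=O(1)$, while $\chi(K(3k,k))=k+2$ is logarithmic in the number of vertices.

### An algebraic version

A colouring by matrices with fewer than $\chi(G)$ colours is a Kochen–Specker set (compare [11]). Indeed, a Kochen–Specker colouring would select one $Q_x^a$ at each vertex and never select two orthogonal ones, so it would properly colour $G$.

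Ben-Zvi, Ma and Reyes [1] showed that Kochen–Specker contextuality is a feature of pure matrix algebra. One can discard adjoints and positivity, construct an uncolourable set of idempotents over a small ring, and transport it to other rings. The next theorem is a result of this kind for Kneser graphs.

**Theorem C.** $K(n,k)$ has an idempotent colouring with at most $16\lceil n/k\rceil^2$ colours over $\mathbb Z[1/2]$, and hence over every ring in which $2$ is invertible.

The proof, in §2, replaces all the edge conditions by one linear equation at each vertex. For Theorems A and B we solve that equation in positive contractions.

**Notation.** We write $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ for the operator, trace and Hilbert–Schmidt norms. Traces are unnormalised, and $\mathbb E$ denotes a uniform average over a finite index set.

## 2. The matrix-algebra mechanism

The first lemma is a matrix-valued form of the Fourier colouring in [2].

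**Lemma 1.** Let $u_{x,1},\dots,u_{x,c}$ be invertible $d\times d$ matrices with $\sum_ju_{x,j}^{-1}u_{y,j}=0$ for all $x\sim y$.

(a) If they are unitary, then $\chi_q(G)\le c$.

(b) If they lie in $GL_d(\mathbb Z)$ and $c$ is a power of $2$, then $G$ has an idempotent $c$-colouring over $\mathbb Z[1/2]$.

*Proof.* Let $F_1,\dots,F_c$ be the rank-one projections onto the columns of the Fourier matrix in case (a), and of a Hadamard matrix in case (b). Their diagonal entries all equal $1/c$, so
$$(F_a\otimes I)\,\mathrm{diag}(M_1,\dots,M_c)\,(F_a\otimes I)=F_a\otimes\mathbb E_jM_j.$$
Put $D_x=\mathrm{diag}(u_{x,1},\dots,u_{x,c})$ and $Q_x^a=D_x(F_a\otimes I)D_x^{-1}$. The identity, applied to $D_x^{-1}D_y$, gives $Q_x^aQ_y^a=0$. ∎

We combine this with the implication
$$(u_x^{-1}-I)(u_y-I)=0\quad\Longrightarrow\quad u_x^{-1}u_y=u_x^{-1}+u_y-I.\tag{1}$$
No term on the right involves both vertices.

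*Proof of Theorem C.* Call a family of idempotents $(\Pi_x)$ *admissible* if $\Pi_x\Pi_y=0$ for $x\sim y$. Direct sums, transposition and conjugation by a fixed matrix preserve admissibility. The *corner* of $\Pi_x$ is the set of matrices $\Pi_xM\Pi_x$. The coordinate projections $P_x\in M_n(\mathbb Z)$ form an admissible family.

Put $t=\lceil n/k\rceil$. Let $\zeta$ be a root of unity of prime order $p>tn$, and let $O=\mathbb Z[\zeta]$. The $tn$ numbers $(1-\zeta^s)/(1-\zeta)$, $1\le s\le tn$, differ pairwise by units of $O$. Split them into $t$ groups of size $n$. Let $g_j\in GL_n(O)$ have the columns $(1,a,\dots,a^{n-1})^T$, with $a$ in the $j$th group. Any $n$ of these $tn$ columns form a basis of $O^n$.

Fix $x$ and put $P_j=g_jP_xg_j^{-1}$. The ranges of the $P_j$ together contain $tk\ge n$ of the columns. Hence $I=\sum_jP_jY_j$ for some $Y_j\in M_n(O)$, and every $X\in M_n(O)$ can be written as
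$$X=\sum_{i,j}P_i\,(Y_iXY_j^T)\,P_j^T.$$
So the sum of the $t^2$ corners of the idempotents $P_i\oplus P_j^T$ contains every matrix $\begin{pmatrix}0&X\\0&0\end{pmatrix}$.

Add the conjugates of these families by the block swap, and by $\begin{pmatrix}I&0\\w&I\end{pmatrix}$ for $w=I$ and for $w$ the cyclic shift. The last two conjugations send the matrix above to
$$\begin{pmatrix}-Xw&X\\-wXw&wX\end{pmatrix}.$$
The sum of the $4t^2$ corners therefore contains $(-Y)\oplus wYw^{-1}$ for every $Y$ and both choices of $w$. Consequently it contains every traceless diagonal matrix. Add also the family $P_x\oplus0$, whose corner contains a diagonal matrix unit. The sum of the corners now contains $I$.

Pad with zero families until the number $c$ of families is a power of two, with $c\le8t^2$. Call the families $(\Pi_{x,j})$. For each $x$, choose $H_{x,j}$ in the corner of $\Pi_{x,j}$ so that $\sum_jH_{x,j}=-cI$. Omitting subscripts, put
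$$u=\begin{pmatrix}I+H&H\\ \Pi&I\end{pmatrix},\qquad\text{so that}\qquad u^{-1}=\begin{pmatrix}I&-H\\-\Pi&I+H\end{pmatrix}.$$
Both $u-I$ and $u^{-1}-I$ lie in the corner of $\Pi\oplus\Pi$, and $\sum_j(u_{x,j}+u_{x,j}^{-1})=cI$. By (1), for $x\sim y$,
$$\sum_j\big(u_{x,j}^{-1}u_{y,j}+u_{x,j}u_{y,j}^{-1}\big)=cI+cI-2cI=0.$$
Embed $O$ in $M_{p-1}(\mathbb Z)$ and apply Lemma 1(b) to the $2c$ matrices $u_{x,j}^{\pm1}$. ∎

## 3. Tools for restoring self-adjointness

A *$(c,\lambda)$-cover* of $G$, where $\lambda>0$, is a family of complex matrices $0\le B_{x,j}\le I$, $j\in[c]$, with
$$B_{x,j}B_{y,j}=0\quad(x\sim y),\qquad \mathbb E_jB_{x,j}=\lambda I\quad\text{for every }x.$$
By definition, a $(c,\lambda)$-cover gives $\chi^*(G)\le c$.

**Lemma 2.** Suppose $G$ has a $(c,\lambda)$-cover, and let $|\alpha|=|\beta|=1$. Then there are unitaries $u_{x,j}$, $j\in[2c]$, with the following properties.

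- $\mathbb E_ju_{x,j}=((1-\lambda)\alpha+\lambda\beta)I$.
- For $x\sim y$, the normal matrices $u_{x,j}-\alpha I$ and $u_{y,j}-\alpha I$ have orthogonal ranges.

For $(\alpha,\beta)=(1,-1)$ they satisfy
$$\mathbb E_ju_{x,j}^*u_{y,j}=(1-4\lambda)I\qquad(x\sim y).\tag{2}$$
In particular, a $(c,\frac14)$-cover gives $\chi_q(G)\le2c$.

*Proof.* Every point of the closed unit disc is the midpoint of two points of the unit circle. So there are unimodular functions $f^\pm$ on $[0,1]$ with $\frac12(f^+(s)+f^-(s))=(1-s)\alpha+s\beta$. Necessarily $f^\pm(0)=\alpha$.

Take the $2c$ unitaries $f^\pm(B_{x,j})$. They have the stated average, and the range of $f^\pm(B_{x,j})-\alpha I$ lies in that of $B_{x,j}$. Equation (2) follows from (1), and the last assertion from Lemma 1(a). ∎

Call a pair $v_1,v_2\in U(D)$ *expanding* if
$$\sum_{l=1}^2\|A-v_lAv_l^*\|_2^2\ge\tfrac12\big(\|A\|_2^2-|\operatorname{tr}A|^2/D\big)\quad\text{for all }A\in M_D(\mathbb C).$$
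Hastings [12] proved that, for independent Haar unitaries $v_1,v_2$, the norm of the map $A\mapsto\frac14\sum_l(v_lAv_l^*+v_l^*Av_l)$ on the Hilbert space of traceless matrices tends in probability to $\sqrt3/2$. Since $\sqrt3/2<7/8$, such a pair is expanding with probability tending to $1$ as $D\to\infty$.

The next lemma is not new. An inequality of this kind, with its dual form, is derived in [13] from Hastings's theorem and Ricard's Mazur-map estimate. We give a direct proof with explicit constants.

**Lemma 3.** Let $v_1,v_2$ be an expanding pair.

(a) For Hermitian $Y$, $\ \min_{s\in\mathbb R}\|Y-sI\|_1\le400\max_l\|Y-v_lYv_l^*\|_1$.

(b) Every traceless Hermitian $F$ equals $\sum_{l=1}^2(X_l-v_l^*X_lv_l)$ for some Hermitian $X_l$ with $\|X_l\|\le400\|F\|$.

*Proof.* (a) Assume $Y$ is not scalar. Subtract a median eigenvalue and multiply by a nonzero real number. We may then assume that the positive part $\rho$ of $Y$ has trace $1$ and rank at most $D/2$, and that $\|Y\|_1\le2$. It suffices to rule out $\|Y-v_lYv_l^*\|_1\le\delta:=1/200$ for both $l$.

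Suppose these bounds hold. Fix $l$, put $\Delta=Y-v_lYv_l^*$ and $\rho'=v_l\rho v_l^*$, and let $e$ be the support projection of $\rho$. Since $\rho'\ge Y-\Delta$, the matrix $H=e\rho'e-\rho+e\Delta e$ is positive semidefinite. Since $\Delta$ is traceless,
$$\operatorname{tr}H+\operatorname{tr}((I-e)\rho')=\operatorname{tr}(e\Delta)\le\delta/2.$$
Hence $\|e\rho'e-\rho\|_1\le3\delta/2$. By Cauchy–Schwarz,
$$\|\rho'-e\rho'e\|_1\le2\|(I-e)\rho'\|_1\le2\sqrt{\delta/2}.$$
Together these give $\|\rho-\rho'\|_1<1/8$. The Powers–Størmer inequality $\|\sqrt\rho-\sqrt{\rho'}\|_2^2\le\|\rho-\rho'\|_1$ now yields
$$\sum_l\|\sqrt\rho-v_l\sqrt\rho\,v_l^*\|_2^2<\tfrac14.$$
But $(\operatorname{tr}\sqrt\rho)^2\le D/2$, so expansion makes this sum at least $1/4$, a contradiction.

(b) The sums in question form a compact convex set. Its support function at a Hermitian $Y$ is $400\|F\|\sum_l\|Y-v_lYv_l^*\|_1$. By (a), this is at least $\|F\|\min_s\|Y-sI\|_1\ge\operatorname{tr}(FY)$. So no hyperplane separates $F$ from the set. ∎

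## 4. Twelve colours: proof of Theorem A

By Lemma 2 it suffices to construct a $(6,\frac14)$-cover. Set
$$L=40,\qquad\theta=2^{-80},\qquad\varepsilon_0=2^{-164}.$$
We start from a two-colouring with a small defect, place three copies of it in random position, and disperse the defects along a tree.

### Step 1. A two-colouring with a small defect

Put $q=n-2k$. For a vertex $x$, let $\hat x\in\{\pm1\}^n$ equal $+1$ exactly on $x$. For $\omega\in\{\pm1\}^n$, define
$$f_x(\omega)=\begin{cases}1&\text{if }\langle\omega,\hat x\rangle>q,\\-1&\text{if }\langle\omega,\hat x\rangle<-q,\\0&\text{otherwise.}\end{cases}$$
If $x\sim y$, then $\hat x+\hat y$ has exactly $q$ nonzero entries, so $|\langle\omega,\hat x+\hat y\rangle|\le2q$. Therefore
$$f_x(\omega)f_y(\omega)\in\{0,-1\}\qquad(x\sim y).\tag{3}$$

The proportion $\varepsilon$ of points $\omega$ with $f_x(\omega)=0$ does not depend on $x$. The inner product takes $q+1$ values in $[-q,q]$, each with probability at most $n^{-1/2}$. Thus $\varepsilon\le\varepsilon_0$.

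Let $z_x$ be the diagonal projection of size $2^n$ onto $\{f_x=0\}$. Then $r_x=\mathrm{diag}(f_x)+z_x$ is a self-adjoint unitary. Tensor both with an identity matrix so that they have a large size $D$.

### Step 2. Reduction to one equation per vertex

Take six independent Haar unitaries $g_j,h_j\in U(D)$, $j=1,2,3$, the same for all vertices. Fix $x$ and put
$$w_j=g_jr_xh_j^*,\qquad R_j=\begin{pmatrix}0&w_j\\w_j^*&0\end{pmatrix},\qquad Z_j=g_jz_xg_j^*\oplus h_jz_xh_j^*.$$
Each $R_j$ is a self-adjoint unitary commuting with the projection $Z_j$. Let $\mathcal A=M_D\oplus M_D$ be the block-diagonal algebra. We shall find $X_1,X_2,X_3\in\mathcal A$ with
$$X_jR_j=R_jX_j,\qquad0\le X_j\le I-Z_j,\qquad X_1+X_2+X_3=\tfrac32I.\tag{4}$$

Suppose this is done for every $x$. The six positive contractions $B_{x,j}^\pm=X_j(I\pm R_j)/2$ then have average $I/4$. The range of $B_{x,j}^\pm$ consists of vectors of the form $(g_j\xi,\pm h_jr_x\xi)$ with $z_x\xi=0$. For $x\sim y$, and the same $j$ and sign, two such vectors have inner product
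$$\langle\xi,\xi'\rangle+\langle r_x\xi,r_y\xi'\rangle=0$$
by (3). So these matrices form the required cover.

### Step 3. Two properties of the random choice

Let $\Gamma=\langle s_1,s_2,s_3\mid s_1^2=s_2^2=s_3^2=1\rangle$. It acts on $\mathcal A$ by $s_j\cdot Y=R_jYR_j$. Its Cayley graph is the $3$-regular tree. For an edge $e=\{\gamma,\gamma s_j\}$ of this tree, put $Z_e=\gamma\cdot Z_j$. This is well defined, and $\gamma\cdot Z_e=Z_{\gamma e}$ for all $\gamma$ and $e$.

Let $\mathcal E$ be the set of edges whose endpoints have word length at most $L+1$. Then $|\mathcal E|<2^{43}$. We claim that, with probability tending to $1$ as $D\to\infty$:

- **(E)** the pair $w_2w_1^*,\ w_3w_1^*$ is expanding;
- **(O)** $\|Z_eZ_{e'}\|\le\theta$ for all distinct $e,e'\in\mathcal E$.

For fixed $x$, the six matrices $g_j,w_j$ are independent Haar unitaries. So (E) follows from Hastings's theorem.

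For (O), note that $h_jz_xh_j^*=w_j^*g_jz_xg_j^*w_j$. Represent each edge by its label $j$ and its endpoint of even length. A reduced word $s_{i_1}s_{i_2}\cdots$ of even length acts on the two blocks by conjugation with the reduced words $w_{i_1}w_{i_2}^*\cdots$ and $w_{i_1}^*w_{i_2}\cdots$. Hence each block of $Z_eZ_{e'}$ has norm
$$\|z_x\,g_i^*vg_j\,z_x\|,$$
where $i,j$ are the labels of the two edges and $v$ is a word in $w_1,w_2,w_3$ that is nontrivial if $i=j$. In all cases $g_i^*vg_j$ is a nontrivial word in the six unitaries.

Collins and Male [14] proved strong asymptotic freeness: norms of polynomials in independent Haar unitaries and a strongly convergent deterministic family converge almost surely to their values in the reduced free product. So the norm above tends to $\|zuz\|$, where $z$ is a projection of normalised trace $\varepsilon$ and $u$ is a Haar unitary free from $z$. The product of two free projections of trace $\varepsilon\le\frac12$ has norm $2\sqrt{\varepsilon(1-\varepsilon)}$ [15]. This is less than $\theta$, which proves (O).

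There are finitely many vertices, so we can fix $D$ and the $g_j,h_j$ so that (E) and (O) hold for all $x$. From now on $x$ is fixed. The norm of a sum of projections equals the norm of their block Gram matrix $[Z_eZ_{e'}]$. Thus (O) gives
$$\Big\|\sum_{e\in\mathcal E}Z_e\Big\|\le1+|\mathcal E|\theta\le\tfrac32.\tag{5}$$

### Step 4. Small errors can be corrected exactly

Put $J=I\oplus(-I)$, so that $s_j\cdot J=-J$. Define
$$\Phi_j(Y)=(I-Z_j)(Y+s_j\cdot Y)(I-Z_j).$$

**Lemma 4.** Every Hermitian $Y\in\mathcal A$ satisfies $\min_{s\in\mathbb R}\|Y-sJ\|_1\le10^6\delta$, where $\delta=\max_j\|\Phi_j(Y)\|_1$.

*Proof.* Subtracting a multiple of $J$ does not change $Y+s_j\cdot Y$. So we may assume that the minimum is $M=\|Y\|_1$.

Write $Y=Y'\oplus(-Y'')$ and put
$$b=\max_j\|Y+s_j\cdot Y\|_1=2\max_j\|Y'-w_jY''w_j^*\|_1.$$
Conjugation by $w_jw_1^*$ moves $Y'$ by at most $b$ in trace norm. By (E) and Lemma 3(a), some real $s$ satisfies $\|Y'-sI\|_1\le400b$, and then $\|Y''-sI\|_1\le401b$. So $M\le1000b$. Since $s_j\cdot Z_j=Z_j$, we also have
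$$\|Y+s_j\cdot Y-\Phi_j(Y)\|_1\le2\|Z_j(Y+s_j\cdot Y)\|_1\le4\|Z_jY\|_1.$$
Therefore
$$M\le1000\big(\delta+4\max_j\|Z_jY\|_1\big).\tag{6}$$

It remains to bound $\|Z_jY\|_1$. Put $Y_\gamma=(-1)^{|\gamma|}\,\gamma\cdot Y$, where $|\gamma|$ is the word length. For each edge $e=\{\gamma,\gamma'\}$, the difference $\Delta=Y_\gamma-Y_{\gamma'}$ satisfies
$$\|\Delta\|_1\le2M,\qquad\|(I-Z_e)\Delta(I-Z_e)\|_1\le\delta.$$

Fix $j$, and let $\gamma$ range over the $2^L$ reduced words of length $L$ that do not begin with $s_j$. Put $T_\gamma=I-\sum_eZ_e$, where the sum is over the path from $1$ to $\gamma$. By (5), $\|T_\gamma\|\le1$. For an edge $e$ on this path, (O) gives $\|Z_jZ_e\|\le\theta$ and $\|Z_eT_\gamma\|\le(L-1)\theta$. The decomposition
$$\Delta=(I-Z_e)\Delta(I-Z_e)+Z_e\Delta+(I-Z_e)\Delta Z_e$$
then gives $\|Z_j\Delta T_\gamma\|_1\le\delta+2L\theta M$. Telescoping along the path,
$$\|Z_jYT_\gamma\|_1\le\|Z_jY_\gamma\|_1+L\delta+2L^2\theta M.\tag{7}$$

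We average (7) over $\gamma$. Each edge lies on at most half of the paths, so $\mathbb E_\gamma T_\gamma\ge I/4$ by (5). Hence
$$\|Z_jY\|_1\le4\,\mathbb E_\gamma\|Z_jYT_\gamma\|_1.$$
On the other side, $\|Z_jY_\gamma\|_1=\|Z_{e(\gamma)}Y\|_1$, where the edges $e(\gamma)=\{\gamma^{-1},\gamma^{-1}s_j\}$ are distinct members of $\mathcal E$. Cauchy–Schwarz and (5) give
$$\mathbb E_\gamma\|Z_{e(\gamma)}Y\|_1\le\Big(M\,\mathbb E_\gamma\operatorname{tr}\big(Z_{e(\gamma)}|Y|\big)\Big)^{1/2}\le2^{1-L/2}M.$$
Substituting into (6),
$$M\le1000\delta+16000\big(2^{1-L/2}M+L\delta+2L^2\theta M\big)\le641000\,\delta+0.04M.$$
Hence $M\le10^6\delta$. ∎

Each $\Phi_j$ is self-adjoint for the trace pairing. The separation argument of Lemma 3(b) therefore applies to the set of sums $\sum_j\Phi_j(H_j)$, with $H_j\in\mathcal A$ Hermitian and $\|H_j\|\le10^6\|F\|$. It gives the following.

**(C)** Every Hermitian $F\in\mathcal A$ with $\operatorname{tr}(JF)=0$ is a sum $C_1+C_2+C_3$ of Hermitian elements of $\mathcal A$ satisfying
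$$s_j\cdot C_j=C_j,\qquad Z_jC_j=0,\qquad\|C_j\|\le2\cdot10^6\|F\|.$$

### Step 5. An approximate solution, and its correction

Let $e_j=\{1,s_j\}$, and let $\operatorname{dist}$ be the distance in the line graph of the tree. Put
$$N_j=\sum_{1\le \operatorname{dist}(e,e_j)\le L}\big(-\tfrac12\big)^{\operatorname{dist}(e,e_j)}Z_e,\qquad A_j=\tfrac12(I-Z_j)(I-N_j)(I-Z_j).$$
All edges in this sum belong to $\mathcal E$. Both $N_j$ and $A_j$ are $s_j$-invariant, since $s_j$ fixes the edge $e_j$. By (5), $\|N_j\|\le3/4$, so
$$\tfrac18(I-Z_j)\le A_j\le\tfrac78(I-Z_j).\tag{8}$$
By (O),
$$\big\|A_j-\tfrac12(I-Z_j-N_j)\big\|\le\|Z_jN_j\|\le|\mathcal E|\theta\le2^{-37}.$$

The distances from any edge $e$ to $e_1,e_2,e_3$ are $m,m+1,m+1$ in some order, and $(-\frac12)^m+2(-\frac12)^{m+1}=0$. So only edges with $m=L$ contribute to $\sum_j(Z_j+N_j)$. By (5), this sum has norm at most $\frac32\,2^{-L}$. Consequently $F=\frac32I-\sum_jA_j$ satisfies
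$$\|F\|\le2^{-40}+3\cdot2^{-37}<10^{-10}.$$

Moreover $\operatorname{tr}(JF)=0$, because $\operatorname{tr}J=0$, $s_j\cdot J=-J$ and $s_j\cdot A_j=A_j$. By (C), $F=\sum_jC_j$ with $\|C_j\|<1/8$. By (8), the matrices $X_j=A_j+C_j$ satisfy (4). This proves Theorem A. ∎

## 5. General graphs: proof of Theorem B

Choose rank-$r$ projections $P_x\in M_d(\mathbb C)$, orthogonal along edges, with $\tau:=r/d\ge1/(2t)$. Since $G$ has an edge, $\tau\le1/2$.

**Proposition 5.** $G$ has a $(c,\tau/2)$-cover with $c=O(\tau^{-8})$.

*Proof.* Random rotations give an approximate cover, as in remote state preparation [16]. We make it exact using the off-diagonal corners of §2.

Put $\eta=\tau^2/10^4$ and $m=\lceil16/\eta^2\rceil$. Let $D$ be a large multiple of $d$, take independent Haar unitaries $g_1,\dots,g_m\in U(D)$, and set
$$P_{x,i}=g_i(P_x\otimes I)g_i^*,\qquad S_x=\mathbb E_iP_{x,i}.$$
For a unit vector $\psi$, the variables $\langle\psi,P_{x,i}\psi\rangle$ are independent with law $\mathrm{Beta}(\tau D,(1-\tau)D)$. This law is sub-Gaussian with variance proxy $1/(4(D+1))$ [17]. Therefore
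$$\Pr\big(|\langle\psi,S_x\psi\rangle-\tau|>2/\sqrt m\big)\le2e^{-8D}.$$
The unit sphere has a $\frac14$-net of size at most $9^{2D}$. The norm of a Hermitian matrix is at most twice the maximum modulus of its quadratic form on this net. Since $81e^{-8}<1$, a union bound lets us fix $D$ and the $g_i$ so that
$$\|S_x-\tau I\|\le4/\sqrt m\le\eta\quad\text{for all }x.$$
We take $D$ large enough that an expanding pair $v_1,v_2\in U(D)$ exists, and put $v_0=I$.

Fix $x$, and write $S=S_x$ and $E=S-\tau I$. The matrix $E$ is traceless. So is
$$F=-3E-\sum_{l=0}^2v_l^*Ev_l,$$
and $\|F\|\le6\eta$. Take $X_1,X_2$ from Lemma 3(b) for this $F$, and put $X_0=-3E-X_1-X_2$. Then $\|X_l\|\le5000\eta$ for $l=0,1,2$, and
$$\sum_{l=0}^2X_l=-3E,\qquad\sum_{l=0}^2v_l^*X_lv_l=-3E-F=\sum_{l=0}^2v_l^*Ev_l.\tag{9}$$

The Hermitian matrices $T_l=S^{-1}X_lS^{-1}$ have norm at most $5000\eta/(\tau-\eta)^2\le1$. Put $\Pi_{x,ij}=P_{x,i}\oplus P_{x,j}$, and define
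$$V_l=\frac1{\sqrt2}\begin{pmatrix}I&I\\v_l^*&-v_l^*\end{pmatrix},\qquad B_{x,lij}=\frac12\,V_l\,\Pi_{x,ij}\begin{pmatrix}I&T_l\\T_l&I\end{pmatrix}\Pi_{x,ij}\,V_l^*.$$
The $B_{x,lij}$ are $3m^2=O(\tau^{-8})$ positive contractions. They are orthogonal along edges, because the unitaries $V_l$ do not depend on $x$. Finally,
$$\mathbb E_{i,j}B_{x,lij}=\frac12V_l\begin{pmatrix}S&X_l\\X_l&S\end{pmatrix}V_l^*=\frac12\big((S+X_l)\oplus v_l^*(S-X_l)v_l\big).$$
By (9), the average of this over $l$ is $\frac\tau2I$. ∎

**Proposition 6.** If $G$ has a $(c,\lambda)$-cover with $\lambda\le\frac14$, then
$$\chi_q(G)\le4(2c)^{2\ell+1},\qquad\text{where }\ell=\Big\lceil\frac{\ln(2/\lambda^2)}{4\lambda}\Big\rceil.$$

*Proof.* Take the unitaries in (2). For $p=(j_1,\dots,j_\ell)\in[2c]^\ell$, put $W_{x,p}=u_{x,j_1}\cdots u_{x,j_\ell}$. Averaging successively over $j_1,\dots,j_\ell$ gives, for $x\sim y$,
$$\mathbb E_pW_{x,p}^*W_{y,p}=\kappa I,\qquad\kappa=(1-4\lambda)^\ell\in[0,\lambda^2/2].$$
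We cancel the remaining $\kappa$ exactly by a unitary dilation.

Let $\mu\in[0,\lambda]$. Apply Lemma 2 again, with $\alpha=-\mu+i\sqrt{1-\mu^2}$ and $\beta=1$. Write the resulting unitaries as $a_{x,j}+ib_{x,j}$, where $a_{x,j}$ and $b_{x,j}$ are commuting Hermitian matrices whose squares sum to $I$. For $x\sim y$,
$$(a_{x,j}+\mu I)(a_{y,j}+\mu I)=0,\qquad\big(b_{x,j}-\sqrt{1-\mu^2}\,I\big)\big(b_{y,j}-\sqrt{1-\mu^2}\,I\big)=0.$$
The averages are $\mathbb E_ja_{x,j}=(\lambda-(1-\lambda)\mu)I$ and $\mathbb E_jb_{x,j}=(1-\lambda)\sqrt{1-\mu^2}\,I$. Expanding the two products gives $\mathbb E_ja_{x,j}a_{y,j}=\kappa_aI$ and $\mathbb E_jb_{x,j}b_{y,j}=\kappa_bI$, where
$$\kappa_a=-2\lambda\mu+(1-2\lambda)\mu^2,\qquad\kappa_b=(1-2\lambda)(1-\mu^2).$$

Consider the $(2c)^{2\ell+1}$ unitaries
$$U_{x,pjp'}=\begin{pmatrix}I&0\\0&W_{x,p}\end{pmatrix}\begin{pmatrix}a_{x,j}&b_{x,j}\\b_{x,j}&-a_{x,j}\end{pmatrix}\begin{pmatrix}I&0\\0&W_{x,p'}\end{pmatrix}.$$
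Suppressing $j$, the sum of the two diagonal blocks of $U_{x,pjp'}^*U_{y,pjp'}$ is
$$a_xa_y+b_xW_{x,p}^*W_{y,p}b_y+W_{x,p'}^*\big(b_xb_y+a_xW_{x,p}^*W_{y,p}a_y\big)W_{y,p'}.$$
Average over $p$, then $j$, then $p'$. On every edge the result is $\varphi(\mu)I$, where
$$\varphi(\mu)=(1+\kappa^2)\kappa_a+2\kappa\kappa_b.$$
Now $\varphi(0)\ge0$ and $\varphi(\lambda)\le-\lambda^2+2\kappa\le0$. So we can choose $\mu$ with $\varphi(\mu)=0$.

Finally, multiply each $U_{x,pjp'}$ on the right by each of the four Pauli matrices $\sigma\otimes I$, including the identity. Every $2\times2$ block matrix $M$ satisfies
$$\mathbb E_\sigma(\sigma\otimes I)M(\sigma\otimes I)=I_2\otimes\tfrac12(M_{11}+M_{22}).$$
Hence the resulting $4(2c)^{2\ell+1}$ unitaries satisfy the hypothesis of Lemma 1(a). ∎

Proposition 5 gives $\chi^*(G)\le c=O(t^8)$. Proposition 6, with $\lambda=\tau/2$ and $\ell=O(t\log t)$, gives $\log\chi_q(G)=O(t\log^2t)$. This proves Theorem B. ∎

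## 6. Remaining questions

The constants have not been optimised, and the Kneser graphs for which we prove $\chi_q<\chi$ are very large. The best constant that can replace $12$ in Theorem A is at least $3$, since quantum $2$-colourable graphs are bipartite [2]. We have not determined it. We also do not know whether $\chi_q$ is bounded by a polynomial in $\xi_f$, as $\chi^*$ is.
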